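\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\ee}{\varepsilon}
\newcommand{\rulebox}[2]{\begin{center}\fbox{\parbox{0.92\textwidth}{\textbf{#1}#2}}\end{center}}

\title{Self-Testing Arbitrary Circuits with Size-Independent Robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a two-prover game that certifies any observable computed by a real quantum circuit of size $s$ on halves of EPR pairs. Questions have $O(\log s)$ bits, and polynomial-time provers win with certainty. Every strategy that wins with probability $1-\ee$ measures the prescribed observable up to error $O(\sqrt\ee)$, with an absolute constant. Guarantees of this kind were known for Pauli and Clifford observables. Our provers measure many copies of every snapshot of the circuit at once, and the verifier checks that this measurement commutes with a layer of swaps drawn from an expanding set.

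We give two applications. (i) Every real projective measurement in dimension $d$ has a self-test with $\poly(d)$ questions and an explicit robustness bound that does not depend on $d$. This settles the robustness question of Chen, Man\v{c}inska and Vol\v{c}i\v{c}. (ii) Every problem in $\mathsf{DQC1}$ has a one-round two-prover proof system with polylogarithmic communication, constant gap, unconditional soundness and polynomial-time quantum provers. Such proof systems were known for $\mathsf{AM}$. The quantum games PCP conjecture asks for them for $\mathsf{QMA}$, and we do not resolve it.
\end{abstract}

\section{Introduction}

\subsection{Self-Tests, Snapshots, and Twisted Swaps}

A self-test is a game whose near-optimal strategies must use a prescribed state and prescribed measurements, up to local isometries. Its robustness is the distance from the prescribed behaviour, as a function of the losing probability $\ee$. We ask how robustly one can test an observable that is specified by a circuit.

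Let $U_1,\dots,U_T$ be self-inverse gates and let $O_0$ be an observable that we already know how to test. The \emph{snapshots} of the circuit are $O_t=U_tO_{t-1}U_t$, and the goal is to certify $O_T$. The obvious test picks a random $t$ and checks the relation between $O_{t-1}$ and $O_t$. Provers who lie about one step are then caught with probability $1/T$.

We use a grid of registers $(t,j)$ instead, with $0\le t\le T$ and $j\in[M]$. The provers should measure the tensor product $W$ that acts as $O_t$ on every register of row $t$. The \emph{twisted swap} $(U_t\otimes U_t)\,\mathrm{SWAP}$ of the registers $(t-1,j)$ and $(t,j)$ commutes with $W$.

\rulebox{The Twisted Swap Test (informal)}{
\begin{enumerate}
\item Sample a parity $r\in\{0,1\}$ and a set of columns $S\subseteq[M]$.
\item Let $G_{r,S}$ apply the twisted swap to $(t-1,j),(t,j)$ for all $t\equiv r \pmod 2$ and all $j\in S$.
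\item Check that $W$ commutes with $G_{r,S}$, and that $W$ acts as $O_0$ on row $0$.
\end{enumerate}}

Call a register faulty if the provers' operator does not act on it as the correct snapshot. Faults are defined by a measurement, so they form a random subset of the grid. Passing the test means that the law of this subset is nearly invariant under the swaps. After a uniformly random layer of swaps, paired rows have fault counts that differ by about $\sqrt M$ at most. Row $0$ has no faults, so row $T$ has about $T\sqrt M\ll M$ at most. This argument uses only two families of swaps, and so it loses only a constant factor.

A uniformly random $S$ takes $M$ bits to describe. We draw $S$ from a small-bias set, which replaces the complete graph on $\F_2^M$ by an expander. This costs another constant factor and shortens the question to $O(\log M)$ bits.

\subsection{Motivation: Robust Self-Testing and Games with Efficient Provers}

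The Pauli braiding test \cite{NV17} has robustness independent of the number of qubits, and it extends to tensor products of single-qubit Clifford observables \cite{CGJV19}. Its analysis rests on the stability of a finite group, and the gates of a general circuit generate no such group. Chen, Man\v{c}inska and Vol\v{c}i\v{c} \cite{CMV24} proved that every real projective measurement can be self-tested. They left open how to make the test efficient, and they asked for an explicit robustness bound.

The same obstacle appears in complexity theory. The quantum games PCP conjecture \cite{FV15,NN24} asks for a proof system for $\mathsf{QMA}$ with entangled provers, very short messages and efficient honest provers. Natarajan and Nirkhe \cite{NN24} explain why the proof claimed in \cite{NV18} fails. They construct such a system, with polylogarithmic messages, for the classical class $\mathsf{AM}$. We know of no earlier one for a quantum class that is not known to lie in $\mathsf{AM}$.

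\subsection{Our Results}

\subsubsection*{Self-Testing Circuits}

Our circuits consist of Hadamard gates and of phase gates $\ket z\mapsto(-1)^{f(z)}\ket z$, where $f$ is given by a Boolean circuit. They include all Hadamard--Toffoli circuits. A \emph{circuit observable} is an operator $CDC^\dagger$, where $C$ is a circuit and $D$ is a phase gate.

\begin{theorem}[Simplified Version of Theorem~\ref{thm:main}]
Let $R$ be a circuit observable of size $s$. There is a game with $O(\log s)$-bit questions that polynomial-time provers win with certainty. Any strategy that wins with probability $1-\ee$ is $O(\sqrt\ee)$-close to one that shares EPR pairs and answers a designated question by measuring $R$.
\end{theorem}

Two questions in this game have answers of length $\poly(s)$, and all other answers have at most three bits. We can shorten the two long answers at the price of weaker robustness.

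\begin{theorem}[Simplified Version of Theorem~\ref{thm:short}]
The same holds with $\plog(s)$-bit questions and answers, and with error $\plog(s)\cdot\ee^{\Omega(1)}+O(1/s)$.
\end{theorem}

\subsubsection*{Applications}

The first application makes no assumption about circuits or gate sets.

\begin{theorem}[Simplified Version of Theorem~\ref{thm:meas}]
Every real projective measurement in dimension $d$ has a self-test with $\poly(d)$ questions in which statistics that are $\ee$-close to the honest ones force the measurement up to error $O(\ee^{1/4})$. The constant is absolute.
\end{theorem}

The test of \cite{CMV24} is more economical in two respects: its auxiliary answers have constant size, and it does not need our $\poly(d)$ additional EPR pairs.

The second application concerns $\mathsf{DQC1}$, the class of problems solvable with one clean qubit \cite{KL98}. Its complete problems include estimating the normalized trace of a circuit and approximating the Jones polynomial of the trace closure of a braid \cite{SJ08}.

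\begin{theorem}[Simplified Version of Theorem~\ref{thm:dqc}]
Every problem in $\mathsf{DQC1}$ has a one-round two-prover proof system with polylogarithmic communication, constant gap and polynomial-time honest provers. It is sound against unbounded entangled provers.
\end{theorem}

The proof includes an error reduction for one-clean-qubit computations with an inverse-polynomial two-sided gap (Lemma~\ref{lem:amp}). Whether this is possible was asked in \cite{FKM16}.

\subsection{Related Work}

Circuits were first self-tested in \cite{MMMO06}, and general quantum computations can be delegated to two provers \cite{RUV13,CGJV19,Gri19}. In the delegation protocols the communication grows at least linearly with the computation. Multi-controlled phase observables were recently certified in \cite{HOSZ26}, in games with quantum questions. The proof systems of \cite{JNV20a} reach far beyond $\mathsf{QMA}$, but their honest provers are not efficient for quantum problems \cite{NN24}. A different relaxation of the quantum PCP conjecture is studied in \cite{SV26}.

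Several of our ingredients are borrowed. Comparing snapshots by swaps goes back to Kitaev and Watrous \cite{KW00}. Symmetrizing many copies to suppress errors appears in \cite{BBD97}, and swaps on random subsets appear in the product test of \cite{HM13}. Using a spectral gap to pass from a small set of commutation tests to the whole group is the idea of de la Salle \cite{dlS22}, and Lemma~\ref{lem:pauli} is a form of his Pauli test. Our conjugation gadget is in the spirit of Slofstra's \cite{Slo19}. Shortening answers by a PCP of proximity follows \cite{NW19,JNV20a,NN24}. The last step of Theorem~\ref{thm:meas} is post-hoc self-testing, as in \cite{CMV24}. The new part is the twisted swap test and its analysis.

\subsection{Organization}

Section~\ref{sec:rel} develops tests for short relations between observables. Section~\ref{sec:test} gives the circuit test, and Section~\ref{sec:app} the two applications. The appendix proves the Pauli test and the error reduction for $\mathsf{DQC1}$.

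\subsection{Open Questions and Future Directions}

\begin{itemize}
\item Our test certifies what a circuit does to a maximally mixed input. A proof system for $\mathsf{BQP}$ or $\mathsf{QMA}$ must certify its action on one pure input, which has exponentially small weight. We do not know how to do this with short answers.
\item Can one test have logarithmic questions, constant answers and size-independent robustness? Only the basis test of Section~\ref{sec:rel} would need to be improved.
\item It is also asked in \cite{CMV24} whether every real measurement has a self-test of constant size. We do not address this.
\end{itemize}

\section{Preliminaries}

\subsection{Operators and Circuits}

A \emph{reflection} is a Hermitian unitary, and $\tau$ denotes the normalized trace. For $f:\F_2^N\to\F_2$ we write $Z[f]=\sum_z(-1)^{f(z)}\proj z$ and $X[f]=H^{\otimes N}Z[f]H^{\otimes N}$. When $f(z)=a\cdot z$ we write $Z(a)$ and $X(a)$. The size of a circuit counts its wires, its gates and the Boolean circuits defining its phase gates.

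Let $\Phi=2^{-N/2}\sum_z\ket z\ket z$ be $N$ EPR pairs. For an operator $Q$ on $N$ qubits, $Q_A$ and $Q_B$ denote its action on Alice's and Bob's halves, and $\ket Q=Q_A\Phi$. We have
\begin{equation}\label{eq:choi}
Q_AQ'_B\ket O=\ket{QOQ'^{\top}}.
\end{equation}
In particular $Q_A\Phi=Q_B\Phi$ when $Q$ is real and symmetric. We use the same notation on subsets of the qubits.

\subsection{Games and Strategies}

A strategy consists of a unit vector $\psi\in\mathcal H_A\otimes\mathcal H_B$, in finite dimension, and a projective measurement for each prover and each question. By Naimark's theorem, requiring projective measurements does not change the value of a game.

If Alice measures $\{M_o\}$ and Bob measures $\{M'_o\}$, then
\begin{equation}\label{eq:cons}
\sum_o\|M_o\psi-M'_o\psi\|^2=2\Pr[\text{the outcomes differ}].
\end{equation}
The left side is a squared Euclidean distance. Approximate agreement can therefore be chained through a constant number of measurements, at the cost of a constant factor.

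\subsection{Small-Bias Sets and Expansion}

A distribution $\mu$ on $\F_2^N$ is \emph{expanding} if $|\E_{a\sim\mu}(-1)^{a\cdot c}|\le1/2$ for all $c\ne0$. Explicit expanding distributions can be sampled from $O(\log N)$ random bits \cite{NN93}.

\begin{fact}\label{fac:gap}
Let $\rho$ be a unitary representation of $\F_2^N$, let $\Pi$ project onto its invariant vectors, and let $\mu$ be expanding. For every vector $v$,
\[
\tfrac14\max_a\|\rho(a)v-v\|^2\le\|v-\Pi v\|^2\le\E_{a\sim\mu}\|\rho(a)v-v\|^2 .
\]
\end{fact}
\begin{proof}
The first inequality holds because $\rho(a)$ fixes $\Pi v$. For the second, decompose $v=\sum_cv_c$ by characters. The right side equals $\sum_c2(1-\E_a(-1)^{a\cdot c})\|v_c\|^2\ge\sum_{c\ne0}\|v_c\|^2$.
\end{proof}

\subsection{Results Used as Black Boxes}

Theorem~\ref{thm:main} uses none of the following. In each statement $c$ is an absolute constant.

The low individual degree test, with individual degree one, is a game with messages of $O(m\log q)$ bits. Its questions include the points $u\in\F_q^m$. Provers who share a multilinear polynomial $g$ on $\F_q^m$ win with certainty by answering with its restrictions to points and lines.

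\begin{theorem}[\cite{JNV20b}]\label{thm:lidt}
Suppose a strategy wins this test with probability $1-\ee$, and let $\kappa\ge cm$ be an integer. Then Alice and Bob have projective measurements whose outcomes are multilinear polynomials $g^A$ and $g^B$, such that each of the following events has probability at most
\[
\nu=c(\kappa m)^c\big(\ee^{1/c}+q^{-1/c}+e^{-\kappa/(cm^2)}\big):
\]
$g^A\ne g^B$; $g^A(u)$ differs from Bob's answer to a uniformly random point $u$; and the same with the provers exchanged.
\end{theorem}

The \emph{anchored} version of a game replaces each question independently, with probability $1/2$, by a dummy question on which the provers win.

\begin{theorem}[\cite{BVY22}]\label{thm:bvy}
If a game with $a$-bit answers has entangled value at most $1-\gamma$, then the $k$-fold parallel repetition of its anchored version has entangled value at most $(c/\gamma)\exp(-\gamma^ck/(ca))$.
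\end{theorem}

\begin{theorem}[\cite{Shi03} and the Solovay--Kitaev theorem, see \cite{Kup23}]\label{thm:shi}
Every element of $SO(8)$ can be approximated within $\eta$ in operator norm by an efficiently computable three-qubit circuit of $\plog(1/\eta)$ Hadamard and Toffoli gates.
\end{theorem}

\begin{theorem}[\cite{GSLW19,Haa19}]\label{thm:qsp}
Given $\Delta,\eta\in(0,1)$, one can compute in time $\poly(1/\Delta,1/\eta)$ angles $\theta_0,\dots,\theta_L$ such that for all $\varphi\in[0,\pi]$ with $|\cos\varphi|\ge\Delta$, the normalized trace of the $SU(2)$ matrix $e^{i\theta_0\sigma_x}\prod_{l=1}^Le^{i\varphi\sigma_z}e^{i\theta_l\sigma_x}$ is within $\eta$ of $\mathrm{sign}(\cos\varphi)$.
\end{theorem}

This is quantum signal processing for a polynomial approximation of the sign function. We have exchanged the usual roles of $\sigma_x$ and $\sigma_z$. For a matrix in $SU(2)$, the normalized trace is the real part of either diagonal entry.

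\section{Testing Relations Between Observables}\label{sec:rel}

All our games have the same form. The verifier samples a \emph{seed} $\omega$, which determines a constant number of checks. It runs one of these at random, and assigns the two roles in that check to the provers at random. The honest provers share $N$ main and two auxiliary EPR pairs.

A \emph{letter} is a question whose answer is a sign. Each letter $y$ has an \emph{ideal operator}, a real reflection which the honest provers measure. In an arbitrary strategy the provers measure reflections $A_y$ and $B_y$. We often name a letter by its ideal operator. The question contains the name of the letter and those components of the seed on which we say it depends. By default it depends on the whole seed.

\rulebox{Basic Checks}{
\begin{enumerate}
\item \emph{Equality.} Both provers receive the same letter and must agree. This check is included for every letter that occurs.
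\item \emph{Context $\Com(y,y')$.} One prover receives both letters and returns two signs. The other receives one of the letters at random, and must return the corresponding sign.
\item \emph{Context $y''=\phi(y,y')$,} for a function $\phi:\{\pm1\}^2\to\{\pm1\}$. This is the same with three letters, and the three signs must also satisfy the equation.
\end{enumerate}}

We use a context only when its ideal operators commute and satisfy its equation. The honest provers then pass it by measuring these operators jointly.

Letters with ideal operator $Z[f]$ or $X[f]$ on the main qubits are called \emph{diagonal}. They are handled by two further questions, $\mathsf Z$ and $\mathsf X$. The honest answer to these is the outcome $z\in\F_2^N$ of measuring all main qubits in the corresponding basis.

\rulebox{The Basis Test}{
\begin{enumerate}
\item Both provers receive $\mathsf Z$ and must return the same string.
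\item For each diagonal letter $Z[f]$ that occurs, one prover receives $\mathsf Z$ and returns $z$. The other receives the letter and must return $(-1)^{f(z)}$.
\item The same two checks are made for $\mathsf X$.
\end{enumerate}}

Fix a strategy that loses with probability at most $\delta$. For vectors depending on the seed, $v\approx v'$ means $\E_\omega\|v-v'\|^2=O(\delta)$. For operators on Alice's space, $A\approx A'$ means $A\psi\approx A'\psi$. All such operators have norm $O(1)$, and every argument chains $O(1)$ approximations. The equality checks give $A_y\psi\approx B_y\psi$.

We use the basis test only through the following immediate consequence.

\begin{quote}
$(\star)$ The provers have projective measurements $\{Z^A_z\}$ and $\{Z^B_z\}$, with outcomes in $\F_2^N$, that disagree with probability $O(\delta)$. Each diagonal letter $Z[f]$ of the seed satisfies $A_{Z[f]}\approx Z^A[f]:=\sum_z(-1)^{f(z)}Z^A_z$. The same holds for $X$.
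\end{quote}

The first lemma lets us calculate with the provers' operators.

\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item A relation $A\approx A'$ may be multiplied on the left by any bounded operator, and on the right by $A_y$ for any letter $y$ of the seed.
\item A context on $y,y'$ implies $A_yA_{y'}\approx A_{y'}A_y$. The context $y''=\phi(y,y')$ also implies $A_{y''}\approx\phi(A_y,A_{y'})$, where $\phi$ is written as a multilinear polynomial.
\end{enumerate}
\end{lemma}

The second lemma tests relations between letters that do not commute.

\begin{lemma}\label{lem:conj}
Let $p,q,r$ be letters whose ideal operators act on the main qubits and satisfy $pqp=\sigma r$ for a sign $\sigma$. There is a set $\Conj(p,q,\sigma r)$ of $O(1)$ contexts which the honest provers pass, and which implies $A_pA_qA_p\approx\sigma A_r$.
\end{lemma}

From now on the seed contains two independent samples $a,b$ from an expanding distribution $\mu$ on $\F_2^N$. The game contains $\Conj(X(a),Z(b),(-1)^{a\cdot b}Z(b))$.

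\begin{lemma}\label{lem:pauli}
Assume $(\star)$. There are isometries $V_A:\mathcal H_A\to(\mathbb C^2)^{\otimes N}\otimes\mathcal K_A$ and $V_B:\mathcal H_B\to(\mathbb C^2)^{\otimes N}\otimes\mathcal K_B$, and a unit vector $\chi\in\mathcal K_A\otimes\mathcal K_B$, with the following property. Writing $V=V_A\otimes V_B$, we have $V\psi\approx\Phi\otimes\chi$, and $VA_Q\psi\approx Q_A\Phi\otimes\chi$ for each diagonal letter $Q$.
\end{lemma}

We prove Lemma~\ref{lem:pauli} in Appendix~\ref{ap:pauli}. Replace each $A_y$ by the reflection $V_AA_yV_A^\dagger+(I-V_AV_A^\dagger)$, do the same for Bob, and replace $\psi$ by $\Phi\otimes\chi$. This preserves all relations. So after Lemma~\ref{lem:pauli} we may assume that $\psi=\Phi\otimes\chi$.

Call a letter $Q$ \emph{exact} if $A_Q\approx Q_A$. Diagonal letters are exact. By Lemmas~\ref{lem:calc} and~\ref{lem:conj}, a letter is exact if it is tied to exact letters by a product context, or if it is the third argument of a $\Conj$ whose first two arguments are exact.

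The last lemma recognizes an operator from the way it conjugates Pauli operators. For a set $I$ of main qubits, $a_I$ denotes $a$ with the coordinates outside $I$ set to zero.

\begin{lemma}\label{lem:rec}
Let $Q$ be a real reflection on the qubits in $I$, and let $\Pi_Q=\proj Q$ act on both provers' qubits in $I$.
\begin{enumerate}
\item Let $y$ be a letter, and suppose that $y$, $I$ and $Q$ do not depend on $a$. Suppose that for $P=X(a_I)$ and for $P=Z(a_I)$ the game contains $\Conj(y,P,P')$, where $P'$ is an exact letter with ideal operator $QPQ$. Then $A_y\psi\approx\Pi_QA_y\psi$.
\item Let $y$ be any letter with $A_y\psi\approx\Pi_QA_y\psi$, where $I$ consists of all main qubits. Then there are unitaries $J_A$ on $\mathcal K_A$ and $J_B$ on $\mathcal K_B$ with $A_y\psi\approx Q_AJ_A\psi$ and $B_y\psi\approx Q_BJ_B\psi$.
\end{enumerate}
\end{lemma}

\subsection{Calculating with Letters, Proof of Lemma~\ref{lem:calc}}

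Left multiplication is clear. For right multiplication,
\[
AA_y\psi\approx AB_y\psi=B_yA\psi\approx B_yA'\psi\approx A'A_y\psi .
\]
For the second item, let $\tilde A_y,\tilde A_{y'},\tilde A_{y''}$ be the commuting reflections that Alice measures when she receives the context. Each satisfies $\tilde A_y\psi\approx B_y\psi\approx A_y\psi$. Hence
\[
A_yA_{y'}\psi\approx B_{y'}A_y\psi\approx B_{y'}\tilde A_y\psi\approx\tilde A_y\tilde A_{y'}\psi ,
\]
and the right side is symmetric in $y$ and $y'$. Finally $\tilde A_{y''}\approx\phi(\tilde A_y,\tilde A_{y'})$, because Alice's answers satisfy the equation except with probability $O(\delta)$. \qed

\subsection{The Conjugation Gadget, Proof of Lemma~\ref{lem:conj}}

In this proof a letter also stands for Alice's operator. Introduce letters $\xi,\zeta,\alpha,\beta$ with ideal operators $X\otimes I$, $Z\otimes I$, $I\otimes X$ and $I\otimes Z$ on the auxiliary qubits. Include the six contexts of the Mermin--Peres square,
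\[
m_1=\xi\alpha,\quad m_2=\beta\zeta,\quad m_3=\beta\xi,\quad m_4=\zeta\alpha,\quad m_5=m_3m_4,\quad m_5=-m_2m_1 .
\]
They give $\beta\xi\zeta\alpha\approx-\beta\zeta\xi\alpha$, and so $\xi\zeta\approx-\zeta\xi$.

Write $P_\pm=(1\pm\zeta)/2$. Introduce four more letters by the contexts
\[
q'=P_+q+P_-,\qquad r'=P_++\sigma P_-r,\qquad y=q'r',\qquad p'=\xi p .
\]
Include also $\Com(y,p')$, $\Com(\xi,q)$, $\Com(\xi,r)$ and $\Com(\zeta,p)$. The ideal operator of $y$ is $P_+q+\sigma P_-r$. It commutes with the ideal operator of $p'$ because $pqp=\sigma r$, so the honest provers pass.

In an arbitrary strategy, $\xi$ and $\zeta$ approximately commute with $p,q,r$. Lemma~\ref{lem:calc} gives
\[
P_+q+\sigma P_-r\approx y\approx p'yp'\approx P_-\,pqp+\sigma P_+\,prp .
\]
Put $\Delta=\sigma r-pqp$. Multiplying on the left by $P_-$ gives $P_-\Delta\approx0$. Multiplying this by $\xi$ on both sides gives $P_+\Delta\approx0$. Adding the two gives $\Delta\approx0$. \qed

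\subsection{Recognizing an Operator, Proof of Lemma~\ref{lem:rec}}

For the first item, Lemma~\ref{lem:conj} and exactness give $A_yP_A\approx(QPQ)_AA_y$. Put $v=Q_AA_y\psi$, which does not depend on $a$. Since $P_B\psi=P_A\psi$,
\[
P_AP_Bv=P_AQ_AA_yP_A\psi\approx P_AQ_A(QPQ)_AA_y\psi=v .
\]
Apply Fact~\ref{fac:gap} to the representations $a\mapsto X(a_I)_AX(a_I)_B$ and $a\mapsto Z(a_I)_AZ(a_I)_B$. The product of their invariant projectors is the projector onto EPR pairs on $I$. So $v$ is close to the range of this projector, and applying $Q_A$ proves the claim.

For the second item, write $\Pi_QA_y\psi=\ket Q\otimes L\chi$, where $L=\bra QA_y\ket\Phi$ is a contraction on $\mathcal K_A$. Let $L=J_A|L|$ with $J_A$ unitary. Since $(1-t)^2\le1-t^2$ on $[0,1]$,
\[
\|(J_A-L)\chi\|^2\le1-\|L\chi\|^2=\|(I-\Pi_Q)A_y\psi\|^2 .
\]
Hence $A_y\psi\approx Q_AJ_A\psi$. The vector $B_y\psi\approx A_y\psi$ is also close to the range of $\Pi_Q$, and $\ket Q=Q_B\Phi$. So the same argument applies to Bob. \qed

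\section{The Circuit Test}\label{sec:test}

Let $R_1,\dots,R_k$ be circuit observables on $n$ qubits, of total size at most $s\ge2$. Let $\pi$ be a distribution on $[k]$ from which the verifier can sample.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$, a number $N=\poly(s)$, and a game with a $\poly(s)$-time verifier and a letter $R_i$ for each $i\in[k]$, such that the following hold.
\begin{enumerate}
\item Questions have $O(\log s)$ bits. Two questions have $N$-bit answers, and all other answers have at most three bits.
\item Provers who share $N+2$ EPR pairs can win with certainty in time $\poly(s)$. They answer the letter $R_i$ by measuring $R_i$ on $n$ designated qubits.
\item If a strategy wins with probability $1-\ee$, then there are a local isometry $V=V_A\otimes V_B$ and a unit vector $\chi$ such that
\[
\|V\psi-\Phi\otimes\chi\|^2\le C\ee\qquad\text{and}\qquad\E_{i\sim\pi}\|VA_{R_i}\psi-(R_i)_A\Phi\otimes\chi\|^2\le C\ee .
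\]
The same holds for Bob.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:short}
Theorem~\ref{thm:main} remains true if item 1 is replaced by the requirement that all questions and answers have $\plog(s)$ bits, and $C\ee$ is replaced by $C\big((\log s)^C\ee^{1/C}+s^{-2}\big)$.
\end{theorem}

Both theorems rest on a statement about random subsets of a grid. Let $T\ge1$ and $M=(T+1)^8$. A \emph{configuration} is an array $x=(x_{t,j})$ of bits, indexed by $0\le t\le T$ and $j\in[M]$. Write $N_t(x)=\sum_jx_{t,j}$. For $r\in\{0,1\}$ and $S\subseteq[M]$, let $\sigma_{r,S}$ exchange $x_{t-1,j}$ and $x_{t,j}$ for all $t\in[T]$ with $t\equiv r\pmod2$ and all $j\in S$.

\begin{lemma}\label{lem:grid}
Let $u$ be a nonnegative function on configurations with $\sum_xu(x)^2=1$, and draw $x$ with probability $u(x)^2$. Suppose that $\Pr[N_0>0]\le\eta$, and that $\|u-u\circ\sigma_{r,S}\|^2\le\eta$ for all $r$ and $S$. Then $\E[N_T/M]\le9\eta$.
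\end{lemma}

We now define the game. Pad the circuits with identity gates so that each has $T\ge1$ gates. For a given $i$, write
\[
R=R_i=U_T\cdots U_1DU_1\cdots U_T .
\]
Every gate is a real reflection. A register consists of the $n$ wires of the circuit and a control wire. Define
\[
O_0=\proj0\otimes I+\proj1\otimes D,\qquad O_t=U_tO_{t-1}U_t .
\]
Then $O_0$ is a phase gate and $O_T=\proj0\otimes I+\proj1\otimes R$. The $N=(n+1)(T+1)M$ main qubits form the registers $(t,j)$. The designated qubits are the $n$ circuit wires of register $(T,1)$.

The seed is $(i,a,b,r,S,j)$, with independent components. Here $i\sim\pi$ and $a,b\sim\mu$. The bit $r$ and the column $j\in[M]$ are uniform, and $S$ is drawn from an expanding distribution on $\F_2^M$. We use the following letters.

\begin{itemize}
\item $W$ acts as $O_t$ on every register of row $t$. The letters $W$ and $R$ depend only on $i$.
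\item $G$ applies $(U_t\otimes U_t)\,\mathrm{SWAP}$ to the registers $(t-1,j')$ and $(t,j')$, for all $t\in[T]$ with $t\equiv r\pmod 2$ and all $j'\in S$. We write $G=KF$, where $K$ collects the swaps and the Hadamard gates and $F$ collects the phase gates. These are commuting real reflections, and $F$ is diagonal. The letters $G$ and $K$ depend only on $(i,r,S)$.
\item $E$ swaps the registers $(T,1)$ and $(T,j)$. It depends only on $j$.
\item $W_0$ is the diagonal letter that acts as $O_0$ on every register of row $0$. We write $a_0$ for the restriction of $a$ to row $0$.
\item $X_*$ is the diagonal letter $X$ on the control wire of register $(T,1)$.
\end{itemize}

Both $K$ and $E$ permute the wires and apply Hadamard gates to some of them. So they conjugate each of $X(a)$ and $Z(a)$ to an operator $X(a')Z(b')$ in which $a'$ and $b'$ have disjoint supports.

\rulebox{The Circuit Test}{
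\begin{enumerate}
\item The equality checks, the basis test, and $\Conj(X(a),Z(b),(-1)^{a\cdot b}Z(b))$.
\item \emph{Layers.} For $Q\in\{K,E\}$ and $P\in\{X(a),Z(a)\}$, with $QPQ=X(a')Z(b')$: the context $P'=X(a')\cdot Z(b')$, and $\Conj(Q,P,P')$. Also the context $G=K\cdot F$.
\item \emph{Swaps.} $\Com(G,W)$ and $\Com(E,W)$.
\item \emph{First row.} For $P\in\{X(a_0),Z(a_0)\}$, with a letter $P'$ whose ideal operator is $W_0PW_0$: $\Conj(W_0,P,P')$ and $\Conj(W,P,P')$.
\item \emph{Output.} With a letter $Y$ whose ideal operator is $X_*R$: $\Conj(W,X_*,Y)$ and the context $R=X_*\cdot Y$.
\end{enumerate}}

\subsection{Faults Cannot Accumulate, Proof of Lemma~\ref{lem:grid}}

For $f$ with values in $[0,1]$ and any $\sigma=\sigma_{r,S}$, the triangle inequality gives
\begin{equation}\label{eq:tri}
\sqrt{\E f(x)}\le\sqrt{\E f(\sigma x)}+\sqrt\eta .
\end{equation}
Take $S=[M]$ and $r\equiv t$, and let $f$ be the indicator of $N_t>0$. Then $\sqrt{\Pr[N_t>0]}\le\sqrt{\Pr[N_{t-1}>0]}+\sqrt\eta$. Hence $\Pr[N_t>0]\le(t+1)^2\eta$, and
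\[
\Pr[x\ne0]\le(T+1)^3\eta .
\]

Next define
\[
f_r(x)=\min\Big\{1,\ \frac1M\sum_{t\in[T],\ t\equiv r}|N_t(x)-N_{t-1}(x)|\Big\}.
\]
Fix $x$ and let $S$ be uniformly random. For $t\equiv r$, the value of $N_t-N_{t-1}$ at $\sigma_{r,S}x$ is a sum of at most $M$ independent uniform signs. So $\E_Sf_r(\sigma_{r,S}x)\le T/\sqrt M$, and this expectation vanishes when $x=0$. Square \eqref{eq:tri} and average over $S$ to obtain
\[
\E f_r\le2\eta+\frac{2T}{\sqrt M}\Pr[x\ne0]\le4\eta .
\]
Every configuration satisfies $N_T/M\le\mathbf 1[N_0>0]+f_0+f_1$. Taking expectations finishes the proof. \qed

\subsection{Completeness and Soundness, Proof of Theorem~\ref{thm:main}}

A seed is described by $O(\log s)$ bits, which gives item 1. Every ideal operator is a real reflection with a circuit of size $\poly(s)$. The ideal operators satisfy all the tested relations. In particular $G$ commutes with $W$ because $U_tO_{t-1}U_t=O_t$, and $WX_*W=X_*R$ by the form of $O_T$. This gives item 2.

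For item 3 take $\delta=\ee$. We use only $(\star)$ and the checks outside the basis test. By Lemma~\ref{lem:pauli} we may assume that $\psi=\Phi\otimes\chi$.

\paragraph{The layers.} The letters $P'$ in check 2 are exact. Lemma~\ref{lem:rec} therefore gives $A_K\approx K_AJ$ for a unitary $J$ on $\mathcal K_A$, and likewise for $E$. Since $F$ is exact,
\[
A_G\approx A_KA_F\approx K_AJF_A=G_AJ .
\]
So the second item of Lemma~\ref{lem:rec} applies to both $Q=G$ and $Q=E$. It gives unitaries $J_A,J_B$, depending on $Q$ and on the seed, with
\begin{equation}\label{eq:layer}
A_Q\psi\approx Q_AJ_A\psi,\qquad B_Q\psi\approx Q_BJ_B\psi .
\end{equation}

\paragraph{The faults.} Let $v=A_W\psi$. This is a unit vector that depends only on $i$. Let $\Pi_{t,j}=\proj{O_t}$ act on Alice's and Bob's copies of register $(t,j)$. For a configuration $x$, let $\Pi^x$ be the product over all registers of $\Pi_{t,j}$ where $x_{t,j}=0$, and of $I-\Pi_{t,j}$ where $x_{t,j}=1$. These projectors sum to the identity. Put
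\[
u(x)=\|\Pi^xv\| .
\]

Let $Q\in\{G,E\}$. Let $\sigma$ be the corresponding permutation of the grid: $\sigma_{r,S}$ for $G$, and the exchange of $(T,1)$ and $(T,j)$ for $E$. By check 3 and \eqref{eq:layer},
\[
Q_AJ_Av\approx A_QA_W\psi\approx A_WA_Q\psi\approx A_WB_Q\psi\approx Q_BJ_Bv .
\]
Thus $v\approx\Gamma v$ for the unitary $\Gamma=Q_AQ_BJ_AJ_B^\dagger$.

By \eqref{eq:choi}, $(U_t)_A(U_t)_B$ exchanges $\ket{O_{t-1}}$ and $\ket{O_t}$. The unitaries $J_A,J_B$ commute with every $\Pi^x$. Hence $\Gamma^\dagger\Pi^x\Gamma=\Pi^{\sigma x}$, and $\|\Pi^x\Gamma v\|=u(\sigma x)$. It follows that
\begin{equation}\label{eq:inv}
\E_\omega\|u-u\circ\sigma\|^2\le\E_\omega\sum_x\|\Pi^x(v-\Gamma v)\|^2=O(\delta).
\end{equation}

For fixed $i$ and $r$, the maps $u\mapsto u\circ\sigma_{r,S}$ form a unitary representation of $\F_2^M$. So Fact~\ref{fac:gap} strengthens \eqref{eq:inv} to
\[
\E_i\max_{r,S}\|u-u\circ\sigma_{r,S}\|^2=O(\delta),
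\]
where the maximum is over all subsets $S$.

In check 4, the first conjugation makes $P'$ exact. Lemma~\ref{lem:rec} then applies with $y=W$ and $Q=W_0$, where $I$ is row $0$. It gives $\E_i\Pr[N_0>0]=O(\delta)$, with $x$ drawn according to $u^2$.

Lemma~\ref{lem:grid}, applied for each $i$, now yields $\E_{i,j}\Pr[x_{T,j}=1]=O(\delta)$. For the permutation $\sigma$ belonging to $E$ we have
\[
\Pr[x_{T,1}=1]\le2\Pr[x_{T,j}=1]+2\|u-u\circ\sigma\|^2 .
\]
Together with \eqref{eq:inv}, this shows that $v\approx\Pi_{T,1}v$.

\paragraph{The output.} On register $(T,1)$, equation \eqref{eq:choi} gives $(X_*)_B\ket{O_T}=(O_TX_*O_T)_A\ket{O_T}=(X_*R)_A\ket{O_T}$. Therefore
\[
A_W(X_*)_A\psi=(X_*)_Bv\approx(X_*R)_Av=(X_*R)_AA_W\psi .
\]
Multiplying on the right by $A_W$ gives $A_W(X_*)_AA_W\approx(X_*R)_A$. By check 5, first $Y$ and then $R$ is exact. Finally $B_R\psi\approx A_R\psi\approx R_A\psi=R_B\psi$. \qed

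\subsection{Shortening the Answers, Proof of Theorem~\ref{thm:short}}

It suffices to replace the basis test by a test with short messages that still implies $(\star)$. We describe the test for $Z$; the one for $X$ is the same. Let $\mathcal F$ be the set of functions $f$ that occur in a diagonal letter for some seed. It has $\poly(s)$ members, and each has a circuit of size $\poly(s)$. We may assume that $s$ is large.

\paragraph{A classical encoding.} We need a polynomial-time map $z\mapsto y(z)\in\{0,1\}^{2^m}$, with $m=\Theta(\log s)$, and a nonadaptive decoder. On input $f\in\mathcal F$, the decoder makes $L=\plog(s)$ queries, uses $\plog(s)$ coins, and outputs $0$, $1$ or $\bot$. The requirements are these.
\begin{enumerate}
\item[(a)] On the string $y(z)$ the decoder always outputs $f(z)$.
\item[(b)] For every string $y$ there is a $z(y)$ such that, for every $f$, the decoder outputs $1-f(z(y))$ with probability at most $s^{-2}$.
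\end{enumerate}
Encode $(f(z))_{f\in\mathcal F}$ by a locally decodable code with polynomial length and polylogarithmically many queries \cite{BFLS91}. Append a PCP of proximity showing that the codeword arises in this way from some $z$ \cite{BGH06,Din07}, with proximity parameter equal to the decoding radius. Both procedures have perfect completeness, and the proof is computable from $z$ in polynomial time.

The decoder runs each procedure $O(\log s)$ times. It outputs $\bot$ if the proof is ever rejected, and the majority decoded value otherwise. If the first part of $y$ is far from every valid codeword, the output is $\bot$ except with probability $s^{-2}$. Otherwise a nearby valid codeword defines $z(y)$. This proves (b).

\paragraph{The test.} Let $q=2^{m^2}$. The honest provers measure $z$ and answer according to the multilinear extension $g:\F_q^m\to\F_q$ of $y(z)$.

\rulebox{The Short Basis Test}{
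\begin{enumerate}
\item The low individual degree test.
\item For each diagonal letter $Z[f]$, sample the decoder's coins, which determine positions $c_1,\dots,c_L\in\{0,1\}^m$. Sample uniform directions $v_1,\dots,v_L\in\F_q^m$. The first prover receives $f$, the coins and the directions. It returns polynomials $h_1,\dots,h_L$ of degree at most $m$; honestly, $h_l(\lambda)=g(c_l+\lambda v_l)$. Let $e$ be the decoder's output on the bits $\mathbf 1[h_l(0)\ne0]$, and reject if $e=\bot$. With equal probability, the second prover receives
\begin{enumerate}
\item the point $c_l+\lambda v_l$ for uniform $l\in[L]$ and $\lambda\in\F_q\setminus\{0\}$, and must answer $h_l(\lambda)$; or
\item the letter $Z[f]$, and must answer $(-1)^e$.
\end{enumerate}
\end{enumerate}}

All messages have $\plog(s)$ bits. The honest provers are efficient and always pass.

\paragraph{Soundness.} Suppose the game is won with probability $1-\ee$. Theorem~\ref{thm:lidt} with $\kappa=m^4$ gives outcomes $g^A,g^B$ and an error $\nu\le\plog(s)\,\ee^{\Omega(1)}+s^{-\omega(1)}$. For a polynomial $g$, let $y_g$ be the string $(\mathbf 1[g(c)\ne0])_{c\in\{0,1\}^m}$. Let $Z^A$ and $Z^B$ be the measurements with outcomes $z(y_{g^A})$ and $z(y_{g^B})$. They disagree with probability at most $\nu$.

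The point $u=c_l+\lambda v_l$ is uniform. By \eqref{eq:cons} we may chain Alice's value $h_l(\lambda)$, Bob's answer to $u$, the value $g^A(u)$, and the value $g^B(u)$. So if Alice answers the line question and Bob measures $g^B$, then $h_l(\lambda)\ne g^B(u)$ with probability $O(\ee+\nu)$.

Neither of these two measurements depends on $(l,\lambda)$, and two distinct polynomials of degree at most $m$ agree in at most $m$ points. Hence every $h_l$ is the restriction of $g^B$ to its line, except with probability $O(L(\ee+\nu))$. In that case $e$ is the decoder's output on $y_{g^B}$.

The distribution of $g^B$ does not depend on the decoder's coins. So property (b) gives $e=f(z(y_{g^B}))$, except with probability $O(\delta)$ for
\[
\delta=L(\ee+\nu)+s^{-2}.
\]
Now chain $A_{Z[f]}$, $B_{Z[f]}$, Alice's value $(-1)^e$, $Z^B[f]$ and $Z^A[f]$. This proves $(\star)$ for this $\delta$. The proof of Theorem~\ref{thm:main} then applies unchanged. \qed

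\section{Applications}\label{sec:app}

In the first application we take the dimension to be $d=2^n$ with $n\ge3$. A measurement in any other dimension can be padded to this form. We label its outcomes by strings in $\F_2^n$.

\begin{theorem}\label{thm:meas}
Let $\{E_o\}$ be a real projective measurement on $\mathbb C^d$. There is a set of $\poly(d)$ questions, and an honest strategy on $\poly(d)$ EPR pairs in which Bob answers one question by measuring $\{E_o\}$, with the following property. Take any strategy whose answer distribution, on every pair of questions, is within total variation distance $\ee$ of the honest one. Let $\{F_o\}$ be Bob's measurement for that question. Then for some local isometry $V$ and unit vector $\chi$,
\[
\|V\psi-\Phi\otimes\chi\|^2\le C\ee\qquad\text{and}\qquad\sum_o\|VF_o\psi-(E_o)_B\Phi\otimes\chi\|^2\le C\sqrt\ee ,
\]
where $C$ is an absolute constant.
\end{theorem}

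A one-clean-qubit computation applies a circuit $U$ to the state $\proj0\otimes I/2^{n-1}$ and measures the first qubit. It returns $0$ with probability $(1+\tau(Z_1UZ_1U^\dagger))/2$. So a promise problem lies in $\mathsf{DQC1}$ if it reduces in polynomial time to distinguishing
\begin{equation}\label{eq:dqc}
\tau(Z_1UZ_1U^\dagger)\ge\theta+\Delta\qquad\text{from}\qquad\tau(Z_1UZ_1U^\dagger)\le\theta-\Delta .
\end{equation}
Here $U$ consists of arbitrary one- and two-qubit gates, $\theta\in[-1,1]$, and $\Delta\in(0,1]$ is at least inverse polynomial.

\begin{theorem}\label{thm:dqc}
Every promise problem in $\mathsf{DQC1}$ has a one-round two-prover proof system with a classical polynomial-time verifier and $\plog|x|$ bits of communication on input $x$. On yes-instances, polynomial-time quantum provers who share EPR pairs are accepted with probability at least $2/3$. On no-instances, every entangled strategy is accepted with probability at most $1/3$.
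\end{theorem}

The proof uses the following error reduction, which we prove in Appendix~\ref{ap:amp}.

\begin{lemma}\label{lem:amp}
Given $U$, $\theta$, $\Delta$ and an integer $\ell\ge1$, one can compute a Hadamard--Toffoli circuit $U'$ in time $\poly(|U|,1/\Delta,\ell)$ with the following property. The quantity $\tau(Z_1U'Z_1U'^\dagger)$ is at least $1-1/\ell$ in the first case of \eqref{eq:dqc}, and at most $-1+1/\ell$ in the second.
\end{lemma}

\subsection{Arbitrary Real Measurements, Proof of Theorem~\ref{thm:meas}}

For $b\in\F_2^n$ let $R_b=\sum_o(-1)^{b\cdot o}E_o$. There is one matrix $Q\in SO(d)$ such that $R_b=QD_bQ^\top$ for all $b$, where each $D_b$ is a phase gate of size $\poly(d)$.

The matrix $Q$ is a product of $O(d^2)$ rotations, each in the plane of two basis vectors that are adjacent in a Gray code. Such a rotation acts on one qubit, controlled on all the others. If its angle is $\vartheta$, it equals $\varrho(\vartheta/2)Z[f]\varrho(-\vartheta/2)Z[f]$. Here $\varrho$ is the uncontrolled rotation of the target qubit, and $f$ indicates that the controls hold and the target is $1$. So Theorem~\ref{thm:shi} gives a circuit $\tilde Q$ of size $\poly(d)$ with $\|\tilde Q-Q\|\le1/(2d)$.

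The difference $R_b-\tilde QD_b\tilde Q^\top$ is real and symmetric, and has norm at most $1/d$. Expand it in the symmetric Pauli operators $X(a')Z(b')$, those with $a'\cdot b'=0$. There are at most $d^2$ coefficients and their $\ell_2$ norm is at most $1/d$, so their $\ell_1$ norm is at most $1$. Each of these Pauli operators is a circuit observable, since controlled-NOT, controlled-$Z$ and Hadamard gates diagonalize it. Thus
\[
R_b=\sum_lc_{b,l}R_{b,l},\qquad\sum_l|c_{b,l}|\le2,
\]
for a list of circuit observables $R_{b,l}$ of total size $\poly(d)$.

Apply Theorem~\ref{thm:main} to this list, with $\pi(b,l)$ proportional to $|c_{b,l}|$. Add one question, which Bob honestly answers by measuring $\{E_o\}$ on the designated qubits. A strategy as in the statement wins the circuit test with probability at least $1-\ee$, and this gives $V$ and $\chi$.

Put $F(b)=\sum_o(-1)^{b\cdot o}F_o$, and consider
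\[
\beta=\E_b\sum_lc_{b,l}\bra\psi A_{R_{b,l}}F(b)\ket\psi
\]
with $b$ uniform. The honest value of $\beta$ is $\E_b\tau(R_b^2)=1$, so $\beta\ge1-4\ee$. Transport $\{F_o\}$ by $V_B$, assigning the complement of the range to any one outcome. By Theorem~\ref{thm:main} and the Cauchy--Schwarz inequality, $\beta$ is within $O(\sqrt\ee)$ of
\[
\E_b\bra{\Phi\otimes\chi}(R_b)_AF(b)\ket{\Phi\otimes\chi}.
\]
This is the probability that the outcomes agree when Alice measures $\{E_o\}$ and Bob measures $\{F_o\}$ on $\Phi\otimes\chi$. The theorem follows from \eqref{eq:cons} and $(E_o)_A\Phi=(E_o)_B\Phi$. \qed

\subsection{Succinct Games for One Clean Qubit, Proof of Theorem~\ref{thm:dqc}}

Short inputs can be decided directly, so assume that $|x|$ is large. Apply Lemma~\ref{lem:amp} with $\ell=|x|$. Let $R_1=Z_1$ and $R_2=U'Z_1U'^\dagger$, let $\pi$ be uniform, and let $s=\poly(|x|)$ bound both $|x|$ and the total size.

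With probability $1/2$ the verifier runs the game of Theorem~\ref{thm:short}. Otherwise it sends the letter $R_1$ to Alice and the letter $R_2$ to Bob, and accepts if their answers agree.

The honest answers in the second check agree with probability $(1+\tau(R_1R_2))/2$. So on a yes-instance the honest provers win with probability at least $1-1/\ell$.

On a no-instance, suppose a strategy wins with probability $1-\ee$. The second check gives $\bra\psi A_{R_1}B_{R_2}\ket\psi\ge1-4\ee$. Theorem~\ref{thm:short} gives
\[
\bra\psi A_{R_1}B_{R_2}\ket\psi\le\tau(R_1R_2)+O(\sqrt\delta)\le-1+1/\ell+O(\sqrt\delta),
\]
where $\delta=\plog(s)\,\ee^{\Omega(1)}+s^{-2}$. Hence $\ee\ge1/\plog(s)$.

By Theorem~\ref{thm:bvy}, $\plog(s)$ parallel repetitions of the anchored game bring the soundness error below $1/3$. The honest provers play the repetitions independently, and lose with probability at most $\plog(s)/\ell\le1/3$. \qed

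\appendix
\section{Omitted Proofs}

\subsection{The Pauli Test, Proof of Lemma~\ref{lem:pauli}}\label{ap:pauli}

By $(\star)$, every $f$ satisfies $\|Z^A[f]\psi-Z^B[f]\psi\|=O(\sqrt\delta)$, and the same holds for $X$. Write $X^A(a)$ and $Z^A(b)$ for the operators belonging to linear functions. These are exact representations of $\F_2^N$.

\paragraph{Commutation.} Put
\[
d(a,b)=\|X^A(a)Z^A(b)\psi-(-1)^{a\cdot b}Z^A(b)X^A(a)\psi\|.
\]
Lemma~\ref{lem:conj} and $(\star)$ give $\E_{a,b\sim\mu}d(a,b)^2=O(\delta)$.

Fix $b$, and consider the representation $\rho(a)=(-1)^{a\cdot b}X^A(a)X^B(a)$ and the vector $v=Z^A(b)\psi$. Then $\|\rho(a)v-v\|$ is within $O(\sqrt\delta)$ of $d(a,b)$. By Fact~\ref{fac:gap},
\[
\max_ad(a,b)^2=O\Big(\delta+\E_{a\sim\mu}d(a,b)^2\Big).
\]
Hence $\E_{b\sim\mu}d(a,b)^2=O(\delta)$ for every $a$. Repeating the argument with $X$ and $Z$ exchanged gives $d(a,b)^2=O(\delta)$ for all $a$ and $b$. Moving the operators to Bob's side gives the same bound for him.

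\paragraph{The isometry.} For $p=(a,b)$ write $P(p)=X(a)Z(b)$ and $P^A(p)=X^A(a)Z^A(b)$. The $4^N$ vectors $\ket{P(p)}$ on two new $N$-qubit registers are orthonormal. So
\[
V_A\phi=2^{-N}\sum_p\ket{P(p)}\otimes P^A(p)^\dagger\phi
\]
defines an isometry. Its first new register holds the main qubits, and the rest is $\mathcal K_A$. Define $V_B$ in the same way.

For $p=(a,b)$ and $p'=(a',b')$ we have $P(p)P(p')=(-1)^{a'\cdot b}P(p+p')$. Comparing the coefficients of $\ket{P(p+p')}$, with $p'$ uniform, gives
\begin{align*}
\|P(p)V_A\psi-V_AP^A(p)\psi\|^2
&=\E_{p'}\big\|(-1)^{a'\cdot b}Z^A(b')X^A(a')\psi-Z^A(b+b')X^A(a')Z^A(b)\psi\big\|^2\\
&=\E_{p'}d(a',b)^2=O(\delta).
\end{align*}
The same holds for Bob. So $\psi'=V\psi$ is moved by $O(\sqrt\delta)$ by every $X(a)_AX(a)_B$ and every $Z(b)_AZ(b)_B$. The averages of these two families over uniform $a$ and $b$ are projectors whose product is $\proj\Phi$. Hence $\psi'\approx\Phi\otimes\chi$ for some unit vector $\chi$.

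\paragraph{Nonlinear functions.} On the state $\psi'$, let Alice measure her main qubits in the standard basis, and let Bob perform the measurement $Z^B$ transported by $V_B$. For every $b$ we have $Z(b)_A\psi'\approx VZ^B(b)\psi$. So the two outcomes have the same inner product with $b$, except with probability $O(\delta)$. Averaging over uniform $b$ shows that the outcomes are equal, except with probability $O(\delta)$. Therefore, for every $f$,
\[
Z[f]_A\psi'\approx VZ^B[f]\psi\approx VZ^A[f]\psi .
\]
The same argument applies to $X$, and $(\star)$ completes the proof. \qed

\subsection{Error Reduction with One Clean Qubit, Proof of Lemma~\ref{lem:amp}}\label{ap:amp}

Let $A=Z_1$, $B=UZ_1U^\dagger$ and $\Lambda=(AB+BA)/2$. Then $\|\Lambda\|\le1$ and $\tau(\Lambda)=\tau(AB)$. Let $\eta=1/(100\ell)$.

Take $k=\lceil4/(\eta\Delta^2)\rceil$ copies of the register, and let $\bar\Lambda$ be the average of the $k$ commuting copies $\Lambda_1,\dots,\Lambda_k$ of $\Lambda$. A uniformly random eigenvalue of $\bar\Lambda$ is an average of $k$ independent eigenvalues of $\Lambda$. By Chebyshev's inequality, all but an $\eta$ fraction of the eigenvalues lie within $\Delta/2$ of $\tau(\Lambda)$.

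Add one more qubit. Since $[A\otimes\sigma_x,B\otimes\sigma_y]=2i\Lambda\otimes\sigma_z$, we have
\[
e^{i\alpha A\otimes\sigma_x}e^{i\alpha B\otimes\sigma_y}e^{-i\alpha A\otimes\sigma_x}e^{-i\alpha B\otimes\sigma_y}=e^{-2i\alpha^2\Lambda\otimes\sigma_z}+O(\alpha^3).
\]
Each factor on the left is a two-qubit gate, possibly conjugated by $U$. Choose $\alpha$ so that $1/(4k\alpha^2)$ is an integer, and repeat this product that many times for each copy. After a fixed rotation of the extra qubit, we obtain within $O(\alpha)$ the unitary
\[
e^{i\varphi\otimes\sigma_z},\qquad\varphi=\frac\pi2-\frac{\bar\Lambda-\theta}2 .
\]
This uses no clean ancillas.

The spectrum of $\varphi$ lies in $[0,\pi]$, and $\cos\varphi=\sin((\bar\Lambda-\theta)/2)$. So all but an $\eta$ fraction of the eigenvalues of $\cos\varphi$ are at least $\Delta/5$ in the first case of \eqref{eq:dqc}, and at most $-\Delta/5$ in the second. Apply Theorem~\ref{thm:qsp} in each eigenspace of $\bar\Lambda$, with a small enough inverse-polynomial $\alpha$. We obtain a polynomial-size circuit $V$ such that $\mathrm{Re}\,\tau(V)$ is within $4\eta$ of $1$ in the first case and of $-1$ in the second.

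Add a new first wire, and let $U''$ be controlled-$V$ conjugated by a Hadamard gate on that wire. Then $\tau(Z_1U''Z_1U''^\dagger)=\mathrm{Re}\,\tau(V)$.

Write $U''$ with two-qubit gates. Replace each complex entry $x+iy$ by $\left(\begin{smallmatrix}x&-y\\y&x\end{smallmatrix}\right)$, acting on one further qubit. This map preserves products, adjoints and $\mathrm{Re}\,\tau$, and it sends $Z_1$ to $Z_1$. It turns each two-qubit gate into an element of $SO(8)$. Approximating these gates by Theorem~\ref{thm:shi}, to total error $\eta$, gives $U'$. \qed

\end{document}
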